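# HOLOMORPHIC CURVES WITH BOUNDARY AND POSITIVE CURRENTS IN COMPLEX MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract**

Harvey and Lawson showed that a 1-cycle in a hermitian manifold satisfies their linking inequalities for forms exactly when it bounds a positive current. We prove that positive currents are limits of holomorphic curves, with no loss in area or in boundary length:

*In any complex manifold, a compactly supported positive current $T$ of bidimension $(1,1)$ with boundary of finite mass is a weak limit of normalized holomorphic curves with boundary, whose areas tend to $\mathbf M(T)$ and whose boundary lengths tend to $\mathbf M(dT)$.*

In particular, the closed positive currents are exactly the limits of holomorphic curves with negligible boundary. This yields a sharp duality between isoperimetric inequalities for holomorphic curves and taming forms, and a version of Kleiman's criterion on every compact Kähler manifold. The boundary cannot be dispensed with: we show that Demailly's approximation conjecture fails for curves on a rational threefold.

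**Table of contents.**

1. Introduction.
2. The Approximation Theorem.
3. Nearly Holomorphic Surfaces.
4. Multivalued Holomorphic Corrections.
5. Linking and Isoperimetric Conditions.
6. Closed Curves Do Not Suffice.

## 1. Introduction

Let $X$ be a complex manifold of dimension $n$ with a hermitian metric, and let $\omega$ be its $(1,1)$-form. A **bordered curve** in $X$ is a holomorphic map $h:V\to X$, smooth up to the boundary, from a compact Riemann surface with smooth boundary. We allow $V$ to be disconnected and of any genus, and $\partial V$ to be empty. Set
$$
[h]=h_*[V],\qquad \mathrm{Area}(h)=\int_V h^*\omega,\qquad \mathrm{Length}(h)=\text{the length of } h|_{\partial V}.
$$
Our main result says that these currents account for all positive normal currents of bidimension $(1,1)$.

**Theorem 1.1.** *Let $T$ be a positive current of bidimension $(1,1)$ with compact support in $X$, and suppose $\mathbf M(dT)<\infty$. For every neighborhood $U$ of $\operatorname{supp}T$ there are bordered curves $h_k$ in $U$ and positive integers $N_k$ such that*
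$$
\frac{[h_k]}{N_k}\longrightarrow T\ \text{ weakly},\qquad 
\frac{\mathrm{Area}(h_k)}{N_k}\longrightarrow \mathbf M(T),\qquad 
\frac{\mathrm{Length}(h_k)}{N_k}\longrightarrow \mathbf M(dT).
$$

The manifold need not be compact or Kähler, and it need not carry any closed curve or nonconstant meromorphic function. The theorem is a holomorphic counterpart of Federer's approximation of normal currents by polyhedral chains [F, 4.2.24].

**Corollary 1.2.** *A current $T$ on $X$ is closed and positive of bidimension $(1,1)$ if and only if it is a weak limit of currents $[h_k]/N_k$, where the length of the boundary of $h_k$ in each compact set is $o(N_k)$.*

For closed currents one can ask for approximation by closed subvarieties. Demailly [D₁] proved that on a projective manifold every closed positive current of bidegree $(1,1)$ with algebraic class is a limit of effective real divisors. He proposed the same statement for strongly positive currents of every bidimension $(p,p)$. Babaee and Huh [BH] disproved it for $p=2$, $n=4$, and Adiprasito and Babaee [AB] for all $2\le p\le n-2$. The remaining case $p=1$ also fails, so the boundary in Corollary 1.2 is needed even when there is no cohomological obstruction.

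**Theorem 1.3.** *There is a smooth rational threefold carrying a closed positive current of bidimension $(1,1)$ which is homologous to an algebraic curve, but is not a weak limit of positive real combinations of algebraic curves.*

Alexander and Wermer [AW] characterized the smooth boundaries of positive holomorphic chains in $\mathbf C^n$ by linking numbers. Harvey and Lawson sought a projective version in [HL₁], [HL₂]. In [HL₂, Thm. 4.1] and [HL₃] they also considered linking with forms, which makes sense in any hermitian manifold. They showed in [HL₃] that a $C^1$ cycle satisfying this condition bounds a positive holomorphic chain if each component has a real analytic point. A diffuse cycle bounds no such chain, but Theorem 1.1 gives the geometric meaning of the condition for every 1-cycle of finite mass.

**Theorem 1.4.** *Let $X$ be compact, let $\Gamma$ be a 1-current of finite mass, and let $\Lambda>0$. The following are equivalent.*

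(1) *$\Gamma(\beta)\ge-\Lambda$ for all smooth real 1-forms $\beta$ with $d^{1,1}\beta+\omega\ge0$.*

(2) *There are bordered curves $h_k$ and positive integers $N_k$ with*
$$
\frac{d[h_k]}{N_k}\to\Gamma,\qquad \frac{\mathrm{Length}(h_k)}{N_k}\to\mathbf M(\Gamma),\qquad \limsup\frac{\mathrm{Area}(h_k)}{N_k}\le\Lambda .
$$

Sullivan [S] showed that closed positive currents are the only obstruction to taming forms. We can now replace currents by curves, with the sharp constant.

**Theorem 1.5.** *Let $K\subset X$ be compact, let $\alpha$ be a smooth real 2-form, and let $c>0$. The following are equivalent.*

(1) *There is a smooth real 1-form $\beta$ with $|\beta|<c$ and $(\alpha+d\beta)^{1,1}>0$ on $K$.*

(2) *There are $\epsilon>0$ and a neighborhood $U$ of $K$ such that every bordered curve $h:V\to U$ satisfies*
$$
\int_V h^*\alpha\ \ge\ \epsilon\,\mathrm{Area}(h)-c\,\mathrm{Length}(h).\tag{1.1}
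$$

**Corollary 1.6.** *Let $X$ be a compact Kähler manifold. The class of a closed real $(1,1)$-form $\alpha$ is Kähler if and only if there are $\epsilon,c>0$ such that (1.1) holds for all bordered curves in $X$.*

Curves of large genus are essential in these results. On a compact Kobayashi hyperbolic manifold, holomorphic discs satisfy a linear isoperimetric inequality [Du], so no nonzero current is a limit of discs with negligible boundary. Limits of curves with genus at most proportional to area also have special structure [T], [Di]. The analogous theory for $dd^C$ is Poletsky's theory of discs [P], [R]. There the discs are weighted by Green's functions (cf. [W]), and boundary length is not controlled.

The proof starts from Federer's theorem, which gives nearly holomorphic maps $f:\Sigma\to X$. We have no control on the genus of $\Sigma$, and we do not try to perturb $f$ to a holomorphic map. Instead we find a many-sheeted curve in $\Sigma\times X$ near the graph of $f$. It is cut out by $n$ holomorphic functions on a tube of radius $r$ about the graph, which becomes Stein after $\Sigma$ is punctured. Some branches leave the tube, but they contribute boundary length only $O(r)$ per unit area. The potential on the tube uses coordinates with a moving center, a device from Demailly's regularization theory [D₂].

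We do not treat currents of bidimension $(p,p)$ for $p>1$. Our conventions are
$$
(dT)(\beta)=T(d\beta),\qquad d^C=\frac{i}{2\pi}(\overline\partial-\partial).
$$
Mass is dual to comass, and $\|T\|$ is the mass measure. For positive $T$, Wirtinger's inequality gives $\mathbf M(T)=T(\omega)$.

## 2. The Approximation Theorem

One inequality in Theorem 1.1 is automatic.

**Proposition 2.1.** *Suppose $[h_k]/N_k\to T$. Then $T$ is positive. For every open set $O$, the mass of $dT$ in $O$ is at most the lower limit of $N_k^{-1}$ times the length of the boundary of $h_k$ in $O$.*

**Proof.** Positivity passes to weak limits. The second claim follows from Stokes' Theorem and the lower semicontinuity of mass. ∎

We regard $TX$ as a complex vector bundle by means of $J$. Let $f:\Sigma\to X$ be a smooth map from an oriented Riemannian surface. For computations at a point of $\Sigma$ we use a conformal coordinate $x$ in which the metric at that point is $|dx|^2$, and we write $df(v)=f'v+f''\bar v$. In a holomorphic chart, $f'=f_x$ and $f''=f_{\bar x}$. With the Hilbert–Schmidt norm on $df$,
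$$
|f'|^2+|f''|^2=\tfrac12|df|^2,\qquad f^*\omega=(|f'|^2-|f''|^2)\,dA.\tag{2.1}
$$

**Definition 2.2.** A **weighted surface** in $K\subset X$ is a triple $(\Sigma,f,\chi)$ in which:

- $\Sigma$ is a nonempty compact oriented Riemannian surface, possibly disconnected or with boundary;
- $f:\Sigma\to K$ is smooth and $|df(v)|\le|v|$ for all tangent vectors $v$;
- $\chi:\Sigma\to[0,1]$ is smooth and vanishes near $\partial\Sigma$.

We attach to it the numbers
$$
A=\int dA,\qquad B=\int|\nabla\chi|\,dA,\qquad D=\int|\nabla\chi|^2dA,\qquad E=\int|f''|^2dA .
$$

Theorem 1.1 follows from the next two propositions, which are proved in §3 and §4. In both, $\mathcal F$ is a finite set of smooth real 2-forms on $X$.

**Proposition 2.3.** *Let $T\ne0$ be as in Theorem 1.1, and let $K$ be a compact neighborhood of its support. For every $\eta>0$ there are a weighted surface in $K$ and a positive integer $N$ such that*
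$$
\Big|\frac1N\int\chi f^*\alpha-T(\alpha)\Big|\le\eta\quad(\alpha\in\mathcal F),
$$
$$
A\le(\mathbf M(T)+\eta)N,\qquad B\le(\mathbf M(dT)+\eta)N,\qquad E\le\eta N,\qquad ED\le\eta N^2 .
$$

**Proposition 2.4.** *Let $K$ be a compact subset of an open set $U\subset X$. For every $\epsilon>0$ there is a constant $C_\epsilon$ with the following property. For every weighted surface in $K$ there are a bordered curve $h$ in $U$ and a number $c>0$ such that*
$$
\Big|c\,[h](\alpha)-\int\chi f^*\alpha\Big|\le\epsilon A+C_\epsilon E\quad(\alpha\in\mathcal F),
$$
$$
c\,\mathrm{Length}(h)\le(1+\epsilon)B+\epsilon A+C_\epsilon\big(E+\sqrt{ED}\big).
$$

The essential point is that $C_\epsilon$ does not depend on the genus or the geometry of $\Sigma$.

**Proof of Theorem 1.1.** We may assume that $T\neq0$ and that $\overline U$ is compact. Choose a compact neighborhood $K\subset U$ of $\operatorname{supp}T$ and a finite set $\mathcal F$ containing $\omega$. Given $0<\epsilon<1$, take $C_\epsilon$ from Proposition 2.4, and then $\eta\le\epsilon$ with $C_\epsilon(\eta+\sqrt\eta)\le\epsilon$. The two propositions give a bordered curve $h$ in $U$ and a number $c'=c/N$ with
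$$
|c'[h](\alpha)-T(\alpha)|\le\epsilon(\mathbf M(T)+3)\quad(\alpha\in\mathcal F),
$$
$$
c'\,\mathrm{Length}(h)\le(1+\epsilon)(\mathbf M(dT)+\epsilon)+\epsilon(\mathbf M(T)+2).
$$
Approximate $c'$ by a rational number and take disjoint copies of $h$. We may then suppose that $c'$ is the reciprocal of an integer, at the cost of an arbitrarily small error.

Now let $\epsilon\to0$, and let $\mathcal F$ exhaust a countable set of forms which is uniformly dense on $\overline U$. The normalized areas converge to $T(\omega)$, so the currents converge weakly to $T$. The upper limit of the normalized lengths is at most $\mathbf M(dT)$. Proposition 2.1 gives the opposite inequality. ∎

**Proof of Corollary 1.2.** Sufficiency is Proposition 2.1. For necessity, fix a compact set $K$ and a test function $\varphi\ge0$ equal to $1$ near $K$. The current $d(\varphi T)$ has finite mass and is supported in $X-K$. Apply Theorem 1.1 to $\varphi T$. By Proposition 2.1, the normalized boundary length in $X-K$ already has lower limit at least $\mathbf M(d(\varphi T))$. Hence the normalized length in $K$ tends to zero. Exhaust $X$ by compact sets and take a diagonal sequence. ∎

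## 3. Nearly Holomorphic Surfaces

To produce the weight $\chi$ we add a real variable. Give $Y=(\operatorname{int}K)\times\mathbf R$ the product metric, and let $t$ be the last coordinate.

We use Federer's theorem [F, 4.2.24] in the following form. A normal current $R$ in Euclidean space is a weak limit of real polyhedral chains $P_j$, supported in shrinking neighborhoods of $\operatorname{supp}R$, with
$$
\limsup\,\big(\mathbf M(P_j)+\mathbf M(dP_j)\big)\le\mathbf M(R)+\mathbf M(dR).
$$
By lower semicontinuity, $\|P_j\|\to\|R\|$ and $\|dP_j\|\to\|dR\|$ weakly.

**Lemma 3.1.** *Let $R\ne0$ be a normal 2-current with compact support in $Y$, with $dR$ supported in $\{t=\kappa\}$. There are compact oriented Riemannian surfaces $\Sigma_j$, smooth maps $F_j$ from $\Sigma_j$ into a fixed compact subset of $Y$ which do not increase lengths, and positive integers $N_j$, such that*
$$
N_j^{-1}F_{j*}[\Sigma_j]\to R,\qquad N_j^{-1}F_{j*}(dA)\to\|R\|,\qquad \sup_{\partial\Sigma_j}|t\circ F_j-\kappa|\to0 .
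$$

**Proof.** By Nash's theorem, embed a neighborhood of $K$ isometrically in $\mathbf R^m$. Take chains $P_j$ as above in $\mathbf R^m\times\mathbf R$, with rational coefficients. Add to $P_j$ the vertical cylinder joining $dP_j$ to its projection on $\{t=\kappa\}$. This cylinder is polyhedral, and its mass is at most $\int|t-\kappa|\,d\|dP_j\|$, which tends to zero. We obtain rational polyhedral chains $Q_j\to R$ with $\mathbf M(Q_j)\to\mathbf M(R)$ and with $dQ_j$ supported in $\{t=\kappa\}$.

Clear denominators, and write $N_jQ_j$ without cancellation as a sum of oriented triangles of a simplicial complex. Along an edge not contained in $\{t=\kappa\}$, the two induced orientations occur equally often. Glue the triangles in pairs along these edges. This gives a compact oriented surface $\Sigma_j$ and a piecewise linear map of area $N_j\mathbf M(Q_j)$ which sends $\partial\Sigma_j$ into $\{t=\kappa\}$.

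Give $\Sigma_j$ a smooth structure in which this map is Lipschitz. Approximate the map by a smooth one, uniformly and in $W^{1,2}$. This changes its area and its current arbitrarily little. Compose with the nearest point retraction onto $Y$, whose differential has norm tending to $1$ near $Y$. Call the result $F_j$. Give $\Sigma_j$ the metric pulled back by $F_j$ plus a sufficiently small Riemannian metric.

The first and third assertions now hold, and $\limsup N_j^{-1}\mathrm{Area}(\Sigma_j)\le\mathbf M(R)$. Any weak limit of $N_j^{-1}F_{j*}(dA)$ dominates $\|R\|$ and has no greater total mass, so it equals $\|R\|$. ∎

**Proof of Proposition 2.3.** Put $\Gamma=dT$ and $L=\mathbf M(\Gamma)$, and fix $0<\theta<1/4$. By the definition of mass there is a smooth vector field $\xi$, compactly supported in $\operatorname{int}K$, with
$$
|\xi|\le1,\qquad \Gamma(\iota_\xi\omega)\ge L-\theta^3 .
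$$
Let $\phi_\tau$ be its flow. For $w>0$ put $\kappa=\theta w$, and attach a collar to $T$:
$$
H(\tau,y)=(\phi_\tau(y),\theta\tau),\qquad R_1=H_*([0,w]\times\Gamma),\qquad R=T\times\{0\}+R_1 .
$$
Then $dR=(\phi_{w*}\Gamma)\times\{\kappa\}$. As $w\to0$,
$$
R_1(\omega)=w\,\Gamma(\iota_\xi\omega)+O(w^2),\qquad \mathbf M(R_1)\le wL\sqrt{1+\theta^2}+O(w^2).
$$
Since $\mathbf M(T)=T(\omega)$, for small $w$ we have
$$
\mathbf M(R_1)\le w\big(L+\tfrac12L\theta^2+\theta^3\big),\qquad 
\mathbf M(R)-R(\omega)\le w\big(\tfrac12L\theta^2+3\theta^3\big).\tag{3.1}
$$

Apply Lemma 3.1, take $j$ large, and drop the index. Write $F=(f,t)$ and $L'=L+8\theta$. Since $F$ does not increase lengths, $|f'|^2+|f''|^2+\frac12|\nabla t|^2\le1$. By (2.1) and (3.1),
$$
2E+\frac12\int|\nabla t|^2dA\ \le\ A-\int f^*\omega\ \le\ \tfrac12Nw\theta^2L'.\tag{3.2}
$$
On the closed set $\{t\ge\theta\kappa\}$ the measure $\|R\|$ comes only from $R_1$. So for large $j$,
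$$
\mathrm{Area}\{t\ge\theta\kappa\}\le Nw(1+\theta^2)L'.\tag{3.3}
$$

Let $\chi=\varphi(t)$, where $\varphi$ is a smooth decreasing function with
$$
\varphi=1\ \text{ for } t\le\theta\kappa,\qquad \varphi=0\ \text{ for } t\ge(1-\theta)\kappa,\qquad |\varphi'|\le\frac1{(1-3\theta)\kappa}.
$$
For large $j$, $\chi$ vanishes near $\partial\Sigma$. From (3.2), (3.3) and the Cauchy–Schwarz inequality,
$$
E\le\frac{Nw\theta^2L'}4,\qquad D\le\frac{NL'}{(1-3\theta)^2w},\qquad B\le\frac{NL'\sqrt{1+\theta^2}}{1-3\theta}.
$$
In particular
$$
\frac{ED}{N^2}\le\frac{\theta^2L'^2}{4(1-3\theta)^2},
$$
a bound independent of $w$. Finally, as $j\to\infty$,
$$
\frac AN\to\mathbf M(R)\le\mathbf M(T)+O(w),\qquad \frac1N\int\chi f^*\alpha\to R(\varphi(t)\alpha)=T(\alpha)+O(w).
$$
Choose $\theta$ small, then $w$ small, then $j$ large. ∎

## 4. Multivalued Holomorphic Corrections

This section proves Proposition 2.4. Constants $C$, and those implied by $O(\cdot)$, depend only on $K$, $U$, $\mathcal F$ and the metric of $X$. They never depend on the weighted surface. Constants $C_r$ may also depend on a radius $r$ introduced below. Fix a smooth function $\gamma:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

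**A. Coordinates with a Moving Center.** Choose a compact neighborhood $K_1\subset U$ of $K$. Cover it by finitely many holomorphic charts $\phi_j$, and take a subordinate partition of unity $\mu_j$ near $K_1$. For $a$ near $K_1$ and $y$ near $a$, put
$$
\zeta(a,y)=\sum_j\mu_j(a)\zeta_j(a,y),\qquad \zeta_j(a,y)=d\phi_j(a)^{-1}\big(\phi_j(y)-\phi_j(a)\big)\in T_aX .
$$
There is $r_0>0$ such that, for $a\in K_1$, the map $\zeta(a,\cdot)$ sends a neighborhood of $a$ in $U$ biholomorphically onto the ball of radius $r_0$ in $T_aX$. Denote its inverse by $\mathcal E_a$. We take $r_0$ so small that the points compared below lie in a common chart, and we use that chart to compare tangent vectors.

Each $\zeta_j$ is a holomorphic section of the pullback of $TX$ by the first projection, and $\zeta_j-\zeta=O(|\zeta|^2)$. Therefore
$$
\overline\partial\zeta=\sum_j\overline\partial\mu_j\otimes(\zeta_j-\zeta)
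$$
vanishes to second order on the diagonal. Let $\zeta_y$ be the derivative in $y$. Let $\zeta_a$ and $\zeta_{\bar a}$ be the linear and antilinear parts of the Chern covariant derivative in $a$. Then
$$
\zeta_y=I+O(|\zeta|),\qquad \zeta_a=-I+O(|\zeta|),\qquad \zeta_{\bar a}=O(|\zeta|^2),\tag{4.1}
$$
and the first derivatives of $\zeta_{\bar a}$ are $O(|\zeta|)$.

**B. Control of the Laplacian.** The number $E$ gives no information about second derivatives of $f$. We first replace $f$ by a map whose Laplacian is controlled. Give $f^*TX$ the pulled-back Chern connection $\nabla=\nabla'+\nabla''$.

**Lemma 4.1.** *There is $\rho>0$, depending only on $K$, $U$ and the metric, with the following property. For every weighted surface in $K$ there is a smooth section $s$ of $f^*TX$ over the interior of $\Sigma$ such that*
$$
g=|f''|^2+|s|^2+|\nabla s|^2\qquad\text{satisfies}\qquad \int g\,dA\le CE.\tag{4.2}
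$$
*On $\Sigma_1=\{|s|<\rho\}$, the map $u(x)=\mathcal E_{f(x)}(s(x))$ takes values in $K_1$, and*
$$
\operatorname{dist}(u,f)+|u'-f'|+|u''|\le C\sqrt g,\qquad |u_{x\bar x}|\le C(\sqrt g+g).\tag{4.3}
$$

**Proof.** Take $2\rho<r_0$ so small that $\mathcal E_a(z)\in K_1$ for $a\in K$ and $|z|\le2\rho$. For any section with $|s|\le2\rho$, differentiation of $s=\zeta(f,u)$ gives
$$
\nabla's=\zeta_yu'+\zeta_af'+\zeta_{\bar a}f'',\qquad 
\nabla''s=\zeta_yu''+\zeta_af''+\zeta_{\bar a}f'.\tag{4.4}
$$
Define an $f^*TX$-valued $(0,1)$-form, depending smoothly on $x$ and on the value $s$, by
$$
b(x,s)=\gamma(|s|/\rho)\,(\zeta_af''+\zeta_{\bar a}f').
$$
Here the derivatives of $\zeta$ are evaluated at $(f(x),\mathcal E_{f(x)}(s))$, and $b=0$ for $|s|\ge2\rho$. The form $b$ is bounded, and by (4.1)
$$
|b|\le C(|f''|+\rho|s|).
$$
Consider the Dirichlet problem
$$
(\nabla'')^*\big(\nabla''s-b(x,s)\big)+s=0,\qquad s|_{\partial\Sigma}=0.\tag{4.5}
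$$

The curvature of $f^*TX$ is bounded by $C$, because $f$ does not increase lengths. The Bochner–Kodaira identity therefore gives
$$
\|\nabla s\|^2\le C\big(\|\nabla''s\|^2+\|s\|^2\big)\qquad (s\in W^{1,2}_0),\tag{4.6}
$$
where the norms are $L^2$ norms. So the operator $(\nabla'')^*\nabla''+1$ is invertible from $W^{1,2}_0$ to its dual. The map
$$
s\longmapsto\big((\nabla'')^*\nabla''+1\big)^{-1}(\nabla'')^*b(x,s)
$$
is continuous on $L^2$, and its image is bounded in $W^{1,2}_0$. By Schauder's theorem it has a fixed point, which solves (4.5). Elliptic regularity shows that $s$ is smooth in the interior.

Pairing (4.5) with $s$ gives
$$
\|\nabla''s\|^2+2\|s\|^2\le\|b\|^2\le CE+C\rho^2\|s\|^2 .
$$
If $\rho$ is small, this and (4.6) prove (4.2). The first inequality of (4.3) follows from (4.1) and (4.4).

For the second, put $q=\nabla''s-b$. On $\Sigma_1$ we have $u''=\zeta_y^{-1}q$ and $|q|\le C\sqrt g$. Equation (4.5) gives $|\nabla'q|\le C|s|$. Differentiating $u''=\zeta_y^{-1}q$ with respect to $x$, we find
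$$
|u_{x\bar x}|\le C\big(|\nabla'q|+(|df|+|du|)\,|q|\big)\le C(\sqrt g+g).\qquad∎
$$

From now on $\rho$ is fixed, and the constants $C$ may depend on it.

**C. A Kähler Form on a Tube.** For $0<t<r_0$ consider the tube
$$
W_t=\{(x,y)\ :\ x\in\Sigma_1,\ y=\mathcal E_{u(x)}(z),\ |z|<t\}\subset\Sigma_1\times U .
$$
On it we write $\zeta=\zeta(u(x),y)$. For a tangent vector $(\dot x,\dot y)$ put
$$
\vartheta=\zeta_y\dot y+\zeta_au'\dot x .
$$
This is a vector-valued $(1,0)$-form whose restriction to each fiber is $d\zeta$.

We identify hermitian forms with real $(1,1)$-forms, so that $|\dot y|^2$ is $\omega$ and $|\dot x|^2$ is $dA$. The Levi form $\mathcal L\Phi$ of a function $\Phi$ is then $\frac i2\partial\overline\partial\Phi$.

For a constant $C_0$ and a small $r>0$, set
$$
\psi(z)=\log(|z|^2+r^4)+C_0|z|^2,\qquad \Phi(x,y)=\psi(\zeta).
$$
Let $H$ be the Levi form of $\psi$ on $T_{u(x)}X$ at the point $\zeta$. Note that $H\ge C_0|\cdot|^2$.

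**Lemma 4.2.** *The constant $C_0$ can be chosen so that, for all small $r$, there is a function $\lambda=C+C_rg$ with $\lambda\ge1$ and $g\le r^2\lambda$ for which the forms*
$$
\Omega=\mathcal L\Phi+\lambda|\dot x|^2,\qquad \Omega_0=H(\vartheta)+\lambda|\dot x|^2
$$
*satisfy $\frac12\Omega_0\le\Omega\le\frac32\Omega_0$ on $W_{4r}$.*

**Proof.** First consider $\Psi(a,y)=\psi(\zeta(a,y))$ on the set where $|\zeta|\le4r$, assuming $16C_0r^2\le1$. We claim that
$$
\big|\mathcal L\Psi(\dot a,\dot y)-H(\zeta_y\dot y+\zeta_a\dot a)\big|\le C(|\dot a|^2+|\dot y|^2),\tag{4.7}
$$
with $C$ independent of $r$ and $C_0$.

To see this, use a holomorphic frame of $TX$ in which the metric is Euclidean to first order at the given point $a$. The second derivatives of the metric contribute $O(|\zeta|^2|\dot a|^2)$ to the Levi form of $|\zeta|^2$, hence $O(|\dot a|^2)$ to that of $\Psi$. So we may treat $\psi$ as a fixed function on $\mathbf C^n$. Along a complex line with parameter $\tau$ and direction $v=(\dot a,\dot y)$,
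$$
(\psi\circ\zeta)_{\tau\bar\tau}=H(\zeta_\tau)+H(\zeta_{\bar\tau})+2\operatorname{Re}\psi_{zz}(\zeta_\tau,\zeta_{\bar\tau})+2\operatorname{Re}\psi_z(\zeta_{\tau\bar\tau}).
$$
We have $|D\psi|\le C/|\zeta|$ and $|D^2\psi|\le C/|\zeta|^2$. By part A,
$$
|\zeta_\tau|\le C|v|,\qquad |\zeta_{\bar\tau}|\le C|\zeta|^2|v|,\qquad |\zeta_{\tau\bar\tau}|\le C|\zeta||v|^2 .
$$
This proves (4.7) off the diagonal, and hence everywhere by continuity.

Now substitute $a=u(x)$. The $C^2$ norm of $\Psi$ is at most $C_r$. By the chain rule and (4.3),
$$
\begin{aligned}
\big|\mathcal L\Phi(\dot x,\dot y)-\mathcal L\Psi(u'\dot x,\dot y)\big|
&\le C_r\Big(|u''||\dot x|\big(|du||\dot x|+|\dot y|\big)+|u_{x\bar x}||\dot x|^2\Big)\\
&\le|\dot y|^2+(1+C_rg)|\dot x|^2 .
\end{aligned}
$$
Also $|\dot y|\le C(|\vartheta|+|u'||\dot x|)$ and $|u'|^2\le C(1+g)$. Together with (4.7) this gives
$$
|\mathcal L\Phi-H(\vartheta)|\le C_1|\vartheta|^2+(C_1+C_rg)|\dot x|^2,
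$$
where $C_1\ge1$ is independent of $r$ and $C_0$. Take $C_0=2C_1$ and $\lambda=2(C_1+C_rg)$, enlarging $C_r$ so that $C_r\ge r^{-2}$. ∎

Our model for the multivalued map is the smooth closed positive current
$$
S=\pi^{-n}\Omega^n,
$$
which has bidimension $(1,1)$ on $W_{4r}$. Put
$$
m(t)=\frac{t^2}{t^2+r^4}+C_0t^2,\qquad Q=|\vartheta|^2+r^2\lambda|\dot x|^2 .
$$
Thus $m(t)=1+O(r^2)$ for $r/2\le t\le r$.

**Lemma 4.3.** *For every nonnegative Borel function $\varphi$ on $\Sigma_1$,*
$$
\int_{W_t}\varphi\,S\wedge dA=m(t)^n\int\varphi\,dA\quad(t\le4r),\qquad 
\int_{W_r}\varphi\,S\wedge Q\le Cr^2\int\varphi\lambda\,dA .
$$

**Proof.** On each fiber, $\zeta$ is a holomorphic coordinate and $\Omega$ restricts to $\mathcal L\psi$. Stokes' Theorem for radial functions gives
$$
\int_{|z|<t}(\mathcal L\psi)^n=\pi^nm(t)^n,\qquad 
\int_{|z|<t}(\mathcal L\psi)^{n-1}\wedge\mathcal L|z|^2=\pi^nt^2m(t)^{n-1}.
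$$
The first formula proves the equality. Since $\vartheta$ has only $n$ components, $H(\vartheta)^n\wedge|\vartheta|^2=0$. Lemma 4.2 then gives
$$
\Omega^n\wedge|\vartheta|^2\le\big(\tfrac32\big)^n\,n\,\lambda\,dA\wedge H(\vartheta)^{n-1}\wedge|\vartheta|^2 .
$$
Integration over the fibers yields the inequality. ∎

**D. Making the Tube Stein.** The tube need not be pseudoconvex. We remedy this by removing discs of very small total perimeter from $\Sigma$. Choose a smoothly bounded, relatively compact open set $\Sigma_2\subset\Sigma_1$ containing the support of $\chi\,\gamma(4|s|/\rho)$.

**Lemma 4.4.** *For every $\epsilon'>0$ there are a finite set $P\subset\Sigma_1$, a smooth function $v\ge0$ on $\Sigma_1-P$, and a smooth function $\chi_0:\Sigma_1\to[0,1]$ vanishing near $P$, such that*
$$
\mathcal Lv\ge\lambda\,dA\ \text{ on }\Sigma_2-P,\qquad v\le1\ \text{ on }\operatorname{supp}\chi_0,\qquad \int\big(1-\chi_0+|\nabla\chi_0|\big)dA\le\epsilon'.
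$$

**Proof.** In this proof only, constants may depend on the surface and on $\lambda$. Let $\sigma$ be a smooth radial probability density on $\mathbf C$, supported in $\{|z|<2\}$ and positive on $\{|z|\le1\}$. The function $G=\sigma*\log|z|-\log|z|$ satisfies
$$
0\le G\le\log^+(2/|z|),\qquad \Delta G=2\pi\sigma\ \text{ for } z\ne0 .
$$
Cover $\overline\Sigma_2$ by finitely many discs, each relatively compact in the domain of a coordinate $z_j$ on $\Sigma_1$. For small $\tau>0$ put
$$
v=C'\tau^2\sum_{j,p}G\Big(\frac{z_j-p}\tau\Big),\qquad \chi_0=\prod_{j,p}\Big(1-\gamma\big(|z_j-p|/\tau^3\big)\Big).
$$
Here $p$ runs over the points of $\tau(\mathbf Z+i\mathbf Z)$ within distance $\tau$ of the $j$th disc. Let $P$ be the set of all these centers.

The inequality for $\mathcal Lv$ holds if $C'$ is large, independently of $\tau$. At any point only a bounded number of terms of $v$ are nonzero. Hence $v=O(\tau^2\log(1/\tau))$ on $\operatorname{supp}\chi_0$. There are $O(\tau^{-2})$ centers, and each cutoff has radius $O(\tau^3)$. So the integral in the statement is $O(\tau)$. Take $\tau$ small. ∎

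Let $c_0$ be the value of $\psi$ on the sphere of radius $3r$, and define
$$
W=\{(x,y)\in W_{4r}\ :\ x\in\Sigma_2-P,\ \ \Phi(x,y)+v(x)<c_0\}.
$$
Since $v\ge0$, we have $W\subset W_{3r}$. The Riemann surface $\Sigma_2-P$ has no compact component, because $v$ is strictly subharmonic on it. It therefore has a nonnegative smooth subharmonic exhaustion $v_0$, and a smooth function $v_1$ with $\mathcal Lv_1=\lambda\,dA$.

By Lemmas 4.2 and 4.4, $\Phi+v$ is strictly plurisubharmonic on $W$. So
$$
(c_0-\Phi-v)^{-1}+v_0
$$
is a strictly plurisubharmonic exhaustion, and $W$ is Stein by Grauert's theorem. On $W$ we have
$$
S=(dd^C\Theta)^n,\qquad \Theta=\tfrac12(\Phi+v_1).
$$

The next lemma is standard. Its first step is Bremermann's theorem [B].

**Lemma 4.5.** *Let $\Theta$ be a smooth plurisubharmonic function on a Stein manifold $W$ of dimension $n+1$. On any relatively compact open set $W'$, the current $(dd^C\Theta)^n$ is a weak limit of positive multiples of averages of smooth complex curves closed in $W'$.*

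**Proof.** The Hartogs domain $\{(p,z):|z|<e^{-\Theta(p)}\}$ is Stein. Given $p_0\in W$, extend the function $(1-ze^{\Theta(p_0)})^{-1}$ from the fiber over $p_0$ to a holomorphic function $\sum a_j(p)z^j$ on this domain. Then $|a_j(p_0)|=e^{j\Theta(p_0)}$. For any $\delta>0$, the Cauchy estimates give $|a_j|\le e^{j(\Theta+\delta)}$ on $\overline{W'}$ when $j$ is large.

Use finitely many points $p_0$, and raise the resulting functions to powers of a common large weight. This shows that $\Theta$ is a uniform limit on $\overline{W'}$ of functions $k^{-1}\log|\mathbf a|$, where $\mathbf a$ is a finite vector of holomorphic functions without common zeros there.

Uniform convergence of plurisubharmonic functions implies weak convergence of the powers of $dd^C$ [D₃, Ch. III, §3]. By Crofton's formula, $(dd^C\log|\mathbf a|)^n$ is the average of the inverse images under $[\mathbf a]$ of the projective subspaces of codimension $n$. By Sard's theorem, almost all of these inverse images are smooth curves or empty. ∎

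**E. Cutting the Curves.** Define
$$
\chi_1=\chi\,\chi_0\,\gamma(4|s|/\rho),\qquad \Xi(x,y)=\chi_1(x)\,\gamma(2|\zeta|/r).
$$
The support of $\Xi$ is a compact subset of $W$. Indeed, on it $|\zeta|\le r$ and $v\le1$, while $c_0-\Phi\ge\log5>1$. From the definitions,
$$
0\le\chi-\chi_1\le Cg+(1-\chi_0),\qquad |\nabla\chi_1|\le|\nabla\chi|+C\sqrt g+|\nabla\chi_0|,\tag{4.8}
$$
where $\chi_0$ is extended by $1$, and $\chi_1$ by $0$, outside $\Sigma_1$.

On $\operatorname{supp}\Xi$, the estimates (4.1), (4.3) and $g\le r^2\lambda$ give
$$
\big(\operatorname{dist}(y,f(x))+|f''|\big)|\dot x|+|\dot y-f'\dot x|+\big|\nabla_{(\dot x,\dot y)}\zeta\big|\le C\sqrt Q.\tag{4.9}
$$
For the last term we used
$$
\nabla_{(\dot x,\dot y)}\zeta=\vartheta+O\big((|u''|+r^2|du|)|\dot x|\big).
$$
Since $|f'|\le1$, (4.9) implies
$$
|\dot y|\le|\dot x|+C\sqrt Q.\tag{4.10}
$$
If $\alpha\in\mathcal F$ and $f^*\alpha=a\,dA$, it also implies
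$$
\big|\alpha(\dot y,J\dot y)-a(x)|\dot x|^2\big|\le C\big(|\dot x|\sqrt Q+Q\big)\le C\big(r|\dot x|^2+Q/r\big).\tag{4.11}
$$

Let $Z$ be a smooth complex curve, closed in a neighborhood of $\operatorname{supp}\Xi$. For almost every $\tau\in(0,1)$, the projection $\mathrm{pr}$ to $X$ restricts to a bordered curve
$$
h_\tau:Z\cap\{\Xi\ge\tau\}\to U .
$$
By Fubini's theorem and the coarea formula,
$$
\int_0^1[h_\tau](\alpha)\,d\tau=\int_Z\Xi\,\mathrm{pr}^*\alpha,\qquad 
\int_0^1\mathrm{Length}(h_\tau)\,d\tau=\int_Z|\nabla\Xi|\,|\dot y|.\tag{4.12}
$$
In the last integral the gradient, the velocity $(\dot x,\dot y)$ and the area element refer to a local parameter on $Z$.

Let $\mathcal S$ be the shell $\{r/2\le|\zeta|\le r\}$. By (4.9),
$$
|\nabla\Xi|\le|\nabla\chi_1||\dot x|+Cr^{-1}\mathbf 1_{\mathcal S}\sqrt Q .
$$
Multiply by (4.10), and use $|\dot x|\sqrt Q\le r\sqrt\lambda\,|\dot x|^2+Q/(r\sqrt\lambda)$. We find that $|\nabla\Xi||\dot y|$ is bounded by the semipositive hermitian form
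$$
\mathcal M=\mathbf 1_{\operatorname{supp}\Xi}\left\{|\nabla\chi_1|\Big((1+Cr\sqrt\lambda)|\dot x|^2+\frac{C\,Q}{r\sqrt\lambda}\Big)+\frac Cr\,\mathbf 1_{\mathcal S}\big(|\dot x|^2+Q\big)\right\}.
$$

Let $\mathcal K\subset\mathbf R^{\mathcal F}\times\mathbf R$ be the closure of the set of vectors
$$
\big((c\,[h](\alpha))_{\alpha\in\mathcal F},\ \ell\big),\qquad c>0,\quad \ell\ge c\,\mathrm{Length}(h),
$$
where $h$ runs over the bordered curves in $U$. Disjoint unions show that $\mathcal K$ is a convex cone. By (4.12), it contains
$$
\Big(\big(\textstyle\int_Z\Xi\,\mathrm{pr}^*\alpha\big)_{\alpha\in\mathcal F},\ \int_Z\mathcal M\Big)
$$
for every $Z$. Now apply Lemma 4.5 to obtain currents $S_k\to S$ which are averages of such curves. The form $\mathcal M$ is a sum of continuous semipositive forms multiplied by indicators of compact sets. Hence $\limsup S_k(\mathcal M)\le S(\mathcal M)$, and
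$$
\Big(\big(S(\Xi\,\mathrm{pr}^*\alpha)\big)_{\alpha\in\mathcal F},\ S(\mathcal M)\Big)\in\mathcal K.\tag{4.13}
$$

It remains to estimate this vector. By (4.2),
$$
\int\lambda\,dA\le CA+C_rE .
$$
By Lemma 4.3, each fiber of $W_r$ has mass $1+O(r^2)$, and the shell carries only $O(r^2)$ of it. So (4.8) and (4.11) give
$$
\Big|S(\Xi\,\mathrm{pr}^*\alpha)-\int\chi f^*\alpha\Big|\le CrA+C_rE+C\epsilon'.\tag{4.14}
$$
The same lemma gives
$$
S(\mathcal M)\le\int|\nabla\chi_1|\,(1+Cr\sqrt\lambda)\,dA+Cr\int\lambda\,dA .
$$
Insert (4.8) and $\sqrt\lambda\le C+C_r\sqrt g$, and apply the Cauchy–Schwarz inequality with (4.2). Using $C\sqrt{AE}\le rA+C_rE$, we obtain
$$
S(\mathcal M)\le(1+Cr)B+CrA+C_r\big(E+\sqrt{ED}\big)+\epsilon'\sup_{\Sigma_2}(1+Cr\sqrt\lambda).\tag{4.15}
$$

Choose $r$ so that $Cr\le\epsilon/3$. This choice does not depend on the weighted surface. Then choose $\epsilon'$ so that its contributions to (4.14) and (4.15) are at most $\epsilon A/3$. By (4.13), an actual bordered curve realizes the vector within a further error $\epsilon A/3$. This proves Proposition 2.4, and with it Theorem 1.1. ∎

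## 5. Linking and Isoperimetric Conditions

**A. Linking Forms.** Harvey and Lawson proved the following by the Hahn–Banach Theorem [HL₃, Thm. 2.6]. An arbitrary 1-current $\Gamma$ on a compact hermitian manifold satisfies condition (1) of Theorem 1.4 if and only if $\Gamma=dT$ for a positive current $T$ of bidimension $(1,1)$ with $\mathbf M(T)\le\Lambda$.

**Proof of Theorem 1.4.** If (1) holds, apply Theorem 1.1 to this current $T$. Conversely, if $d^{1,1}\beta+\omega\ge0$, then
$$
(d[h])(\beta)=\int_V h^*d\beta\ge-\mathrm{Area}(h)
$$
for every bordered curve. So (2) implies (1). ∎

**B. Taming Forms.**

**Proof of Theorem 1.5.** If (1) holds, then $|\beta|<c$ and $(\alpha+d\beta)^{1,1}\ge\epsilon\omega$ near $K$ for some $\epsilon>0$. Stokes' Theorem gives (1.1).

Assume (2). Let $\mathcal P$ be the weakly compact convex set of positive currents of bidimension $(1,1)$ and mass one supported in $K$. Let $\mathcal B$ be the convex set of smooth real 1-forms with $|\beta|<c$ on $K$. For $T\in\mathcal P$,
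$$
\sup_{\beta\in\mathcal B}T(\alpha+d\beta)\ \ge\ T(\alpha)+c\,\mathbf M(dT)\ \ge\ \epsilon .
$$
The last inequality is trivial if $\mathbf M(dT)=\infty$, and otherwise it follows from (1.1) and Theorem 1.1. By the minimax theorem there is $\beta\in\mathcal B$ with $T(\alpha+d\beta)>0$ for all $T\in\mathcal P$. Taking $T$ to be a point mass carrying a complex line gives (1). ∎

**Note 5.1.** The case $\alpha=-\omega$ identifies the best isoperimetric constant for holomorphic curves near $K$:
$$
\inf_{U\supset K}\ \sup_{h\text{ in }U}\frac{\mathrm{Area}(h)}{\mathrm{Length}(h)}\ =\ \inf\Big\{\sup_K|\beta|\ :\ d^{1,1}\beta>\omega\ \text{ on }K\Big\}.
$$
Here $U$ runs over the neighborhoods of $K$, the curves have positive area, and either side may be infinite. Thus a neighborhood of $K$ carries an exact taming form exactly when the holomorphic curves near $K$ satisfy a linear isoperimetric inequality.

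**C. Kähler Classes.** We use the criterion of Demailly and Păun [DP]. A real $(1,1)$-class on a compact Kähler manifold is nef if and only if it is nonnegative on $[Y]\wedge\kappa^{\dim Y-1}$ for every irreducible subvariety $Y$ of positive dimension and every Kähler form $\kappa$.

**Proof of Corollary 1.6.** The condition is independent of the metric, so we take $\omega$ to be Kähler. If the class of $\alpha$ is Kähler, (1.1) follows from Stokes' Theorem. Conversely, (1.1) and Theorem 1.1 give $T(\alpha-\epsilon\omega)\ge0$ for every closed positive current $T$ of bidimension $(1,1)$. By the criterion, $\alpha-\epsilon\omega$ is nef. Hence the class of $\alpha$ is Kähler. ∎

## 6. Closed Curves Do Not Suffice

The example places a transcendental class on a surface whose normal bundle is negative.

**Proof of Theorem 1.3.** By the Noether–Lefschetz theorem there is a smooth quartic surface $S\subset\mathbf P^3$ whose Picard group is generated by the hyperplane class $H$. Let $X$ be the blow-up of $\mathbf P^3$ along a smooth intersection of $S$ with a quintic. The proper transform of $S$ is isomorphic to $S$, and we denote it by the same letter. Its normal bundle is $4H-5H=-H$. Every class in $H^2(X;\mathbf R)$ restricts on $S$ to a multiple of $H$.

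Since $h^{1,1}(S)=20$, there is a Kähler form $\kappa$ on $S$ whose class is not a multiple of $H$. Normalize it so that $\kappa\cdot H=4$, and let $T$ be its push-forward to $X$. Then $T$ is closed and positive, and it is homologous in $X$ to a hyperplane section of $S$.

Suppose that positive real combinations $Z_k$ of algebraic curves converge to $T$. Write $Z_k=Z_k'+Z_k''$, where $Z_k'$ collects the components lying in $S$. The masses are bounded, so after passing to a subsequence $Z_k''$ converges to a closed positive current $T''\le T$. This current is supported in $S$. Since no component of $Z_k''$ lies in $S$, we have $Z_k''\cdot S\ge0$, and hence $T''\cdot S\ge0$.

Let $\omega$ be a Kähler form on $X$. Its class restricts to $cH$ on $S$ for some $c>0$. Therefore the class $\{\omega\}+c\{S\}$ vanishes on a tubular neighborhood of $S$, and
$$
\mathbf M(T'')=T''(\omega)=-c\,T''\cdot S\le0 .
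$$
So $T''=0$, and $Z_k'\to\kappa$ as currents on $S$. But the class of each $Z_k'$ in $H^2(S;\mathbf R)$ is a multiple of $H$, and that of $\kappa$ is not. This is a contradiction. ∎

**Note 6.1.** The current $T\times\{\text{point}\}$ on $X\times\mathbf P^{n-3}$ gives an example in every dimension $n\ge3$, since approximating cycles could be pushed forward to $X$. By Theorem 1.1 these currents are nevertheless limits of holomorphic curves with negligible boundary, lying arbitrarily close to their supports.

## References

[AB] K. Adiprasito and F. Babaee, *Convexity of complements of tropical varieties, and approximations of currents*, Math. Ann. **373** (2019), 237–251.

[AW] H. Alexander and J. Wermer, *Linking numbers and boundaries of varieties*, Ann. of Math. **151** (2000), 125–150.

[BH] F. Babaee and J. Huh, *A tropical approach to a generalized Hodge conjecture for positive currents*, Duke Math. J. **166** (2017), 2749–2813.

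[B] H. J. Bremermann, *On the conjecture of the equivalence of the plurisubharmonic functions and the Hartogs functions*, Math. Ann. **131** (1956), 76–86.

[D₁] J.-P. Demailly, *Courants positifs extrémaux et conjecture de Hodge*, Invent. Math. **69** (1982), 347–374.

[D₂] J.-P. Demailly, *Regularization of closed positive currents of type (1,1) by the flow of a Chern connection*, in Contributions to Complex Analysis and Analytic Geometry, Vieweg, 1994, 105–126.

[D₃] J.-P. Demailly, *Complex Analytic and Differential Geometry*, online book, 2012.

[DP] J.-P. Demailly and M. Păun, *Numerical characterization of the Kähler cone of a compact Kähler manifold*, Ann. of Math. **159** (2004), 1247–1274.

[Di] T.-C. Dinh, *Suites d'applications méromorphes multivaluées et courants laminaires*, J. Geom. Anal. **15** (2005), 207–227.

[Du] J. Duval, *Sur le lemme de Brody*, Invent. Math. **173** (2008), 305–314.

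[F] H. Federer, *Geometric Measure Theory*, Springer-Verlag, New York, 1969.

[HL₁] F. R. Harvey and H. B. Lawson, Jr., *Projective linking and boundaries of positive holomorphic chains in projective manifolds, Part I*, arXiv:math/0512379.

[HL₂] F. R. Harvey and H. B. Lawson, Jr., *Projective linking and boundaries of positive holomorphic chains in projective manifolds, Part II*, arXiv:math/0608029.

[HL₃] F. R. Harvey and H. B. Lawson, Jr., *Boundaries of positive holomorphic chains and the relative Hodge question*, arXiv:math/0610533.

[P] E. A. Poletsky, *Holomorphic currents*, Indiana Univ. Math. J. **42** (1993), 85–144.

[R] J.-P. Rosay, *Poletsky theory of disks on holomorphic manifolds*, Indiana Univ. Math. J. **52** (2003), 157–169.

[S] D. Sullivan, *Cycles for the dynamical study of foliated manifolds and complex manifolds*, Invent. Math. **36** (1976), 225–255.

[T] H. de Thélin, *Sur la laminarité de certains courants*, Ann. Sci. École Norm. Sup. **37** (2004), 304–311.

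[W] E. F. Wold, *A note on polynomial convexity: Poletsky disks, Jensen measures and positive currents*, J. Geom. Anal. **21** (2011), 252–255.
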